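\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\begin{document}
\title{Twin totients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that infinitely many pairs of values of Euler's function differ by $2$, which determines the smallest gap that recurs among the totients. There are $X^{1-o(1)}$ such pairs up to $X$, and the same holds with $2$ replaced by twice any totient.
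\end{abstract}
\maketitle

\section{Introduction}
In \cite{FK}, Ford and Konyagin studied the set $\cD$ of positive integers that are a difference of two totients in infinitely many ways. The question of its smallest elements had arisen in work of Fouvry and Waldschmidt \cite{FW} on cyclotomic forms, and differences of totients also appear in Shparlinski's list of open problems (see \cite[\S1]{FK}). Every element of $\cD$ is even, and the twin prime conjecture implies that $2\in\cD$. Ford and Konyagin proved that $\min\cD\le154$, and deduced from the generalized Elliott--Halberstam conjecture that $\cD$ contains every positive even number. Here we show, without any conjecture, that $\min\cD=2$. The proof combines a recent Type~II estimate of OpenAI \cite{OAI} with the dispersion estimate of Fouvry and Radziwi\l\l\ \cite{FR}.

Write $\cV=\{\varphi(n):n\in\N\}$, and put
\[
T_d(X)=\#\{v\le X: v\in\cV,\ v+d\in\cV\}.
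\]
We prove the following lower bound, whose case $t=1$ gives the pairs of the title.

\begin{theorem}\label{thm:main}
For every $t\in\cV$ and all $X$ sufficiently large in terms of $t$, we have
\[
T_{2t}(X)\ge X\exp\bigl(-(\log X)^{1/3}\bigr).
\]
In particular, $2\in\cD$.
\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item One of $v$, $v+2$ is $2\bmod4$ when $v$ is even, and a totient in that class has the form $p^e(p-1)$. Hence $T_2(X)\ll X/\log X$, and $T_2(X)=X^{1+o(1)}$.
\item We construct a number $Q$ such that $Qm$ is a totient for almost every $m$ in a certain set of positive density, and then choose $m$ so that $p=Qm-1$ is prime. The pair is $p-1$, $p+1$. Using a number with many divisors to produce primes goes back to Prachar \cite{Prachar} and is central in \cite{AGP}. The identity $\varphi(n\rad D)=n\varphi(\rad D)$ for $n\mid D$, and the appeal to twin primes when there is a Siegel zero, are used as in Ford, Luca and Pomerance \cite{FLP}.
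\item We do not reach every even difference, the first case left open being $d=6$. For general $d$ one would need $Q$ to be coprime to $d+1$ or to $d-1$, and our construction does not allow this.
\item The paper \cite{OAI} is a preprint. We use one theorem from it, quoted below as Proposition~\ref{prop:II}, and do not reprove it. Our constants are ineffective.
\end{enumerate}
\end{remarks}

\section{Distribution estimates}
Throughout, $x$ is large, $p$ and $\ell$ denote primes, and
\[
L=\log x,\qquad W=\exp(L^{0.24}),\qquad V(z)=\prod_{p\le z}\Bigl(1-\frac1p\Bigr).
\]
A positive integer is \emph{$z$-rough} if it has no prime factor $\le z$. Given $K\in\N$, fix real numbers $0.1<a_1<\dots<a_K<0.11$ and set
\[
\cP_i=\bigl\{\ell:\exp(L^{a_i})\le\ell\le\exp(2L^{a_i})\bigr\},\qquad \cP=\bigcup_{i=1}^K\cP_i.
\]
The sets $\cP_i$ are disjoint for large $x$, and $\sum_{\ell\in\cP_i}1/\ell=\log2+o(1)$. Let $\omega_i(u)$ be the number of $\ell\in\cP_i$ dividing $u$, and define
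\[
w(u)=\prod_{i=1}^K\omega_i(u)2^{1-\omega_i(u)}\in[0,1].
\]
We call a function $F$ on $\N$ \emph{invariant} if $F(\ell u)=F(u)$ for all $u\in\N$ and $\ell\in\cP$. Implied constants may depend on $K$ and the $a_i$ unless they are said to be absolute. They never depend on $F$.

\begin{proposition}[\cite{OAI}, Theorem~3.1]\label{prop:II}
Fix $\delta,A>0$, and let $K$ be sufficiently large in terms of $\delta$ and $A$. Suppose that $x^\delta\le H\le x^{1-\delta}$, that $J\subseteq[x/H,2x/H]$ is an interval, that $F$ is invariant with $|F|\le1$, and that $|\beta_r|\le1$ is supported on the $W$-rough integers in $[H,2H]$. Then
\[
\sum_{m\in J}\sum_r\left(\one_{m\text{ prime}}-\frac{\one_{m\text{ is $W$-rough}}}{V(W)\log m}\right)\beta_rF(mr-1)w(mr-1)\ll_{\delta,A}xL^{-A}.
\]
\end{proposition}
In the notation of \cite{OAI} this is the case $q=\frac12$, $v=0$. The weight used there is $w$ divided by $\prod_i\sum_{\ell\in\cP_i}1/\ell\asymp1$.

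\begin{proposition}[\cite{FR}, Corollary~1.1(i)]\label{prop:I}
Let $|\alpha_n|\le1$ be supported on $(N_1,2N_1]$, and let $J$ be a subinterval of $(N_2,2N_2]$, where $\exp(L^{0.1})\le N_2\le x^{0.001}$. Then for every $A>0$,
\[
\sum_{d\le x^{0.51}}\Biggl|\sum_{\substack{\ell\in J,\ x<\ell n\le2x\\ \ell n\equiv-1\bmod d}}\alpha_n-\frac1{\varphi(d)}\sum_{\substack{\ell\in J,\ x<\ell n\le2x\\(\ell n,d)=1}}\alpha_n\Biggr|\ll_AxL^{-A}.
\]
\end{proposition}
Here we have taken $\varepsilon=0.001$ and $a=-1$ in \cite{FR}, and summed over dyadic ranges of $d$. The primes in $J$ satisfy the Siegel--Walfisz condition required there, and $N_2\le(x^{0.51})^{-11/12}x^{17/36-\varepsilon}$.

Since the moduli in Proposition~\ref{prop:I} go beyond $\sqrt x$, the two estimates can be fed into Chebyshev's identity $\log n=\sum_{p^j\mid n}\log p$. This detects primes for an arbitrary invariant weight.

\begin{theorem}\label{thm:primes}
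Fix $B>0$, and let $K$ be sufficiently large in terms of $B$. Let $F:\N\to[0,1]$ be invariant and supported on even numbers, and suppose that
\[
\cA\coloneqq\sum_{x<u\le2x}F(u)w(u)\ge xL^{-B}.
\]
Then, for sufficiently large $x$,
\[
\sum_{\substack{x<u\le2x\\u+1\text{ prime}}}F(u)w(u)\gg\frac{\cA}{L}.
\]
\end{theorem}

\begin{proof}
Put $a(u+1)=F(u)w(u)$ for $x<u\le2x$, and $a(n)=0$ for all other $n$. For even $u$ define
\[
\mathfrak S(u)=\prod_{p\mid u}\Bigl(1-\frac1p\Bigr)^{-1}\prod_{p\nmid u}\Bigl(1-\frac1{(p-1)^2}\Bigr)\gg1,
\]
and let $\cS=\sum_na(n)\mathfrak S(n-1)$, so that $\cS\gg\cA\ge xL^{-B}$. It suffices to prove that $\sum_pa(p)\log p\ge\frac12\cS$.

We first claim that for every $A>0$,
\begin{equation}\label{eq:typeI}
\sum_{d\le x^{0.51}}\Biggl|\sum_{d\mid n}a(n)-\frac1{\varphi(d)}\sum_{(n-1,d)=1}a(n)\Biggr|\ll_AxL^{-A}.
\end{equation}
Set
\[
\alpha_n=F(n)2^{-\omega_1(n)}\prod_{i=2}^K\omega_i(n)2^{1-\omega_i(n)}
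\quad\text{and}\quad
b(u)=\sum_{\substack{u=\ell n\\\ell\in\cP_1}}\alpha_n.
\]
Then $0\le b(u)\le1$. By invariance, $b(u)=F(u)w(u)$ unless $\ell^2\mid u$ for some $\ell\in\cP_1$. There are $O(x\exp(-L^{0.1}))$ such exceptions $u\le2x$, and each contributes $O(\tau(u+1)+L)$ to \eqref{eq:typeI}. By Cauchy--Schwarz their total is $O_A(xL^{-A})$. We may therefore replace $F(u)w(u)$ by $b(u)$, and \eqref{eq:typeI} follows from Proposition~\ref{prop:I} after splitting $\ell$ and $n$ into dyadic ranges.

Next, let $W\le z\le x^{1/200}$, and let $c_r\in[0,L]$ be supported on the $z$-rough numbers $r\le3\sqrt x$. We claim that
\begin{equation}\label{eq:sieve}
\sum_rc_r\sum_{m\ z\text{-rough}}a(rm)=\bigl(1+O(e^{-L/(200\log z)})\bigr)\cS V(z)\sum_r\frac{c_r}r+O_A(xL^{-A}),
\end{equation}
where the first implied constant is absolute. Let $\lambda_d^\pm$ be the weights of level $x^{1/200}$ from the fundamental lemma of the sieve \cite[Lemma~6.3]{IK}, restricted to squarefree $d$ with no prime factor exceeding $z$. The left side of \eqref{eq:sieve} lies between the two sums $\sum_{r,d}c_r\lambda_d^\pm\sum_{rd\mid n}a(n)$. Here $(r,d)=1$, the product $rd$ determines $r$ and $d$, and $rd\le x^{0.51}$. By \eqref{eq:typeI}, these sums equal
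\[
\sum_ua(u+1)\Biggl(\sum_{(r,u)=1}\frac{c_r}{\varphi(r)}\Biggr)\Biggl(\sum_{(d,u)=1}\frac{\lambda_d^\pm}{\varphi(d)}\Biggr)+O_A(xL^{-A}).
\]
Every prime factor of $r$ exceeds $W$, so the sum over $r$ is $\sum_rc_r/r+O(L^3/W)$. As $u$ is even, the function $d\mapsto\one_{(d,u)=1}/\varphi(d)$ has sieve dimension $1$, uniformly in $u$. The fundamental lemma shows that the sum over $d$ is $1+O(e^{-L/(200\log z)})$ times
\[
\prod_{\substack{p\le z\\p\nmid u}}\Bigl(1-\frac1{p-1}\Bigr)=V(z)\mathfrak S(u)\bigl(1+O(L/W)\bigr).
\]
This proves \eqref{eq:sieve}.

From now on let $z=x^\delta$, where $\delta<\frac1{200}$ is a small absolute constant chosen below. Apply Chebyshev's identity to each $z$-rough $n$ in the support of $a$. The terms with $j\ge2$ contribute $O(xL/z)$ in total. If $n=pr$ with $p>\sqrt x$, then either $n=p$ or $1<r\le3\sqrt x$. Hence
\begin{equation}\label{eq:cheb}
\sum_pa(p)\log p\ge S_0-S_1-S_2+O(xL/z),
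\end{equation}
where
\[
S_0=L\sum_{n\ z\text{-rough}}a(n),\quad
S_1=\sum_{z<p\le\sqrt x}\log p\sum_{m\ z\text{-rough}}a(pm),\quad
S_2=\sum_{\substack{1<r\le3\sqrt x\\r\ z\text{-rough}}}\sum_pa(pr)\log p.
\]
Put $\theta=\delta^{-1}e^{-1/(200\delta)}$. By \eqref{eq:sieve} and Mertens' theorems,
\begin{equation}\label{eq:S01}
S_0=\Bigl(\frac{e^{-\gamma}}\delta+O(\theta)+o(1)\Bigr)\cS,\qquad
S_1=\Bigl(\frac{e^{-\gamma}}{2\delta}-e^{-\gamma}+O(\theta)+o(1)\Bigr)\cS,
\end{equation}
with absolute implied constants.

For $S_2$, we show that
\begin{equation}\label{eq:replace}
\sum_{\substack{1<r\le3\sqrt x\\r\ z\text{-rough}}}\sum_m\left(\one_{m\text{ prime}}\log m-\frac{\one_{m\text{ is $W$-rough}}}{V(W)}\right)a(mr)\ll xL^{-B-1}.
\end{equation}
Let $\Delta=L^{-B-3}$, and cover the range of $r$ by $O(L/\Delta)$ disjoint intervals $[H,(1+\Delta)H)$ with $z\le H\le3\sqrt x$. On each of them, replace the condition $x<mr-1\le2x$ by $x/H<m\le2x/H$. For each $r$ this adds or removes $O(\Delta x/r)$ terms of size $O(L)$, so the total error is $O(\Delta xL^2)$. Now apply Proposition~\ref{prop:II} with $A=2B+6$, inserting the factor $\log m$ by partial summation. Each interval contributes $O(xL^{-2B-5})$, and \eqref{eq:replace} follows. This is the only place where $K$ needs to be large.

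Combining \eqref{eq:replace} with \eqref{eq:sieve}, the latter with $W$ in place of $z$, we get
\[
S_2=(1+o(1))\cS\sum_{\substack{1<r\le3\sqrt x\\r\ z\text{-rough}}}\frac1r+o(\cS).
\]
By the asymptotic formula for rough numbers \cite[Chapter~III.6]{Ten} and partial summation, the sum over $r$ is $\int_1^{1/(2\delta)}\varpi(y)\,dy+o(1)$, where $\varpi$ is Buchstab's function. It satisfies
\[
\int_1^y\varpi(y')\,dy'=(y+1)\varpi(y+1)-1
\quad\text{and}\quad
\varpi(y)=e^{-\gamma}+O(e^{-y})\quad\text{for }y\ge1.
\]
Thus
\[
S_2=\Bigl(\frac{e^{-\gamma}}{2\delta}+e^{-\gamma}-1+O(\theta)+o(1)\Bigr)\cS,
\]
again with an absolute constant. Inserting this and \eqref{eq:S01} into \eqref{eq:cheb}, the terms involving $e^{-\gamma}$ cancel and we are left with
\[
\sum_pa(p)\log p\ge\bigl(1+O(\theta)+o(1)\bigr)\cS.
\]
Since $\theta\to0$ as $\delta\to0$, a sufficiently small absolute $\delta$ makes this at least $\frac12\cS$.
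\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
Fix $K\ge8$ for which Theorem~\ref{thm:primes} holds with $B=5$. For each $i$, let $\nu_i$ be the probability measure on the integers $g>1$ composed of primes in $\cP_i$ that gives $g$ mass proportional to $\omega_i(g)2^{1-\omega_i(g)}/g$. Let $\nu$ be the law of $g_1\cdots g_K$, where the $g_i$ are independent with laws $\nu_i$. Then
\[
\nu(\{g\})=\frac{w(g)}{Zg}\quad\text{for $g$ composed of primes in $\cP$},
\]
where $Z\asymp1$, and every atom of $\nu_i$ has mass $O(\exp(-L^{0.1}))$.

\begin{lemma}\label{lem:window}
There is a number $G$ with $1\le G\le\exp(L^{0.12})$ such that
\[
\rho\coloneqq\nu\bigl((G,\tfrac32G]\bigr)\gg L^{-0.12}
\quad\text{and}\quad
\nu(\cG)\le3\rho,\quad\text{where }\cG=(\tfrac23G,\tfrac94G].
\]
\end{lemma}
\begin{proof}
Let $G$ be a power of $\frac32$ that maximizes $\nu((G,\frac32G])$. The bound for $\nu(\cG)$ is then immediate. With $\sigma=L^{-0.11}$ we have $\ell^\sigma\le e^2$ for $\ell\in\cP$, so
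\[
\sum_gg^\sigma\nu(\{g\})\ll\prod_{\ell\in\cP}(1-\ell^{\sigma-1})^{-1}\ll1.
\]
Hence the numbers $g>\exp(L^{0.12})$ have total mass $O(\exp(-L^{0.01}))$. The others lie in $O(L^{0.12})$ of our intervals. This gives $\rho\gg L^{-0.12}$, and therefore also $G\le\exp(L^{0.12})$.
\end{proof}

Put $M=x/G$, and call $m\in\N$ \emph{admissible} if $m$ is even, $M<m\le\frac43M$, and $m$ has no prime factor in $\cP$. Let $s=\lceil L^{0.15}\rceil$. By an \emph{array} we mean a family of independent random variables $g_{ij}$, for $1\le i\le K$ and $1\le j\le s$, in which $g_{ij}$ has law $\nu_i$. For $\mathbf j=(j_1,\dots,j_K)\in\{1,\dots,s\}^K$, write $g_{\mathbf j}=g_{1j_1}\cdots g_{Kj_K}$, which has law $\nu$. Define
\[
R(m)=\#\{\mathbf j:g_{\mathbf j}\in\cG\text{ and }mg_{\mathbf j}+1\text{ is prime}\}
\quad\text{and}\quad
\kappa=\frac{s^K\rho}L.
\]
Since $K\ge8$, we have $\kappa\ge1$ for large $x$.

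\begin{lemma}\label{lem:first}
If $\cE$ is a set of at least $ML^{-4}$ admissible numbers, then
\[
\sum_{m\in\cE}\E R(m)\gg\kappa\,\#\cE.
\]
\end{lemma}
\begin{proof}
Write each $u\in\N$ as $mg$, where $g$ is composed of primes in $\cP$ and $m$ has no such prime factor. Let $F(u)=1$ if $m\in\cE$, and $F(u)=0$ otherwise. Then $F$ is invariant and supported on even numbers, and $w(u)=w(g)$. If $m\in\cE$ and $G<g\le\frac32G$, then $x<mg\le2x$. So for large $x$,
\[
\cA\ge\#\cE\sum_{G<g\le\frac32G}Zg\,\nu(\{g\})\gg G\rho\,\#\cE\gg xL^{-4.12},
\]
and Theorem~\ref{thm:primes} applies. Conversely, if $m\in\cE$ and $x<mg\le2x$, then $g\in\cG$, and so $w(g)\ll G\nu(\{g\})$. Therefore
\[
\sum_{m\in\cE}\nu\bigl(\{g\in\cG:mg+1\text{ is prime}\}\bigr)\gg\frac{\cA}{GL}\gg\frac{\rho\,\#\cE}L.
\]
Multiplying by $s^K$ gives the result.
\end{proof}

\begin{lemma}\label{lem:moment}
For every fixed $k\in\N$,
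\[
\sum_{m\le2M}\E R(m)^k\ll_kM(\kappa\log L)^k.
\]
\end{lemma}
\begin{proof}
The probability that two entries of the array coincide is $O(s^2\exp(-L^{0.1}))$. Since $R(m)\le s^K$, this event contributes $O_k(M)$. Outside it, the numbers $g_{\mathbf j}$ are distinct.

For distinct integers $h_1,\dots,h_i\in\cG$ with $i\le k$, the upper bound sieve \cite[Theorem~2.3]{HR} gives
\[
\#\{m\le2M:mh_1+1,\dots,mh_i+1\text{ are all prime}\}\ll_k\Bigl(\frac{E}{\varphi(E)}\Bigr)^i\frac{M}{(\log M)^i}\ll_kM\Bigl(\frac{\log L}L\Bigr)^i,
\]
where $E=\prod_ah_a\prod_{a<b}|h_a-h_b|$. Let $N=\#\{\mathbf j:g_{\mathbf j}\in\cG\}$. Expanding $R(m)^k$, we find that when the entries are distinct,
\[
\sum_{m\le2M}R(m)^k\ll_kM\Bigl(1+\frac{N\log L}L\Bigr)^k.
\]

It remains to show that $\E N^k\ll_k(s^K\rho)^k$. Fix $\mathbf j_1,\dots,\mathbf j_{k-1}$. If $\mathbf j_k$ differs from each of them in every coordinate, then $g_{\mathbf j_k}$ is independent of $(g_{\mathbf j_1},\dots,g_{\mathbf j_{k-1}})$ and lies in $\cG$ with probability at most $3\rho$. There are at most $kKs^{K-1}$ other choices of $\mathbf j_k$. As $s\rho\gg1$, it follows that
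\[
\E N^k\le(3s^K\rho+kKs^{K-1})\,\E N^{k-1}\ll_ks^K\rho\,\E N^{k-1},
\]
and we conclude by induction on $k$.
\end{proof}

\begin{lemma}\label{lem:ap}
Suppose that no primitive quadratic character of conductor at most $\exp(L^{0.3})$ has an $L$-function with a real zero $\beta\ge1-L^{-3}$. Then for every $Q\in\N$ with $\log Q\ll L^{0.29}$, there are $\gg ML^{-3}$ admissible $m$ such that $Qm-1$ is prime.
\end{lemma}
\begin{proof}
Let $J=(QM-1,\frac43QM-1]$, so that $\log y\sim L$ for $y\in J$. By the Landau--Page theorem, at most one primitive quadratic character $\chi$ of conductor $q_1\le\exp(L^{0.3})$ has an $L$-function with a real zero $\beta\ge1-L^{-1/2}$. The prime number theorem in progressions (see \cite[Chapter~11]{MV} for both results) gives
\begin{equation}\label{eq:page}
\sum_{\substack{p\in J\\p\equiv-1\bmod q}}\log p=\frac1{\varphi(q)}\int_J\bigl(1-\one_{q_1\mid q}\,\chi(-1)y^{\beta-1}\bigr)\,dy+O\bigl(QMe^{-c\sqrt L}\bigr)
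\quad\text{for }q\le\exp(L^{0.3}).
\end{equation}
Here $c>0$ is absolute, and the term involving $\chi$ is omitted if there is no such character. Let $Y$ be the value of the integral for $q=2Q$. The hypothesis on $\beta$ gives $Y\gg QML^{-2}$.

For squarefree $d$ composed of primes in $\cP$, put $f(d)=\varphi(2Q)/\varphi(2Qd)$. This is multiplicative, with $f(\ell)\in\{\frac1\ell,\frac1{\ell-1}\}$. Thus $\prod_{\ell\in\cP}(1-f(\ell))=2^{-K}+o(1)$, and $\sum_{\ell\in\cP}f(\ell)\le K$ for large $x$. Fix an odd $k$ with $K^{k+1}/(k+1)!\le2^{-K-2}$, and let $\sum'$ denote summation over those $d$ having at most $k$ prime factors. By the Bonferroni inequalities, $\sum'_d\mu(d)f(d)\ge2^{-K-1}$ for large $x$, and
\begin{equation}\label{eq:bonf}
\sum_{\substack{m\text{ admissible}\\Qm-1\text{ prime}}}\log(Qm-1)\ge\sideset{}{'}\sum_d\mu(d)\sum_{\substack{p\in J\\p\equiv-1\bmod2Qd}}\log p.
\end{equation}
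We have $d\le\exp(2kL^{0.11})$, so \eqref{eq:page} applies with $q=2Qd$, and its error terms sum to $O(Me^{-c\sqrt L/2})$.

The integral in \eqref{eq:page} equals $Y$ unless $q_1\mid2Qd$ and $q_1\nmid2Q$. Any such $d$ is a multiple of $q_1/(q_1,2Q)>1$, hence of one fixed prime $\ell_0\in\cP$. The sum of $f(d)$ over these $d$ is $O(1/\ell_0)=O(\exp(-L^{0.1}))$. So the right side of \eqref{eq:bonf} is at least
\[
\frac{2^{-K-1}Y+O\bigl(QM\exp(-L^{0.1})\bigr)}{\varphi(2Q)}+O\bigl(Me^{-c\sqrt L/2}\bigr)\gg ML^{-2}.
\]
Each term on the left is $O(L)$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:multiplier}
For large $x$ there is $Q\in\N$ with $\log Q\ll L^{0.29}$ and the following property. For all but at most $2ML^{-4}$ admissible $m$, we have $Qm=\varphi(n)$ for some $n$ whose prime factors all exceed $\exp(L^{0.1})$.
\end{proposition}
\begin{proof}
Let $\cE$ be the set of admissible $m$ with $\Prob(R(m)>0)\le L^{-0.01}$, and suppose that $\#\cE\ge ML^{-4}$. Take $k=1000$. By Lemma~\ref{lem:first}, H\"older's inequality and Lemma~\ref{lem:moment},
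\begin{align*}
\kappa\,\#\cE\ll\sum_{m\in\cE}\E R(m)
&\le\Biggl(\sum_{m\in\cE}\Prob(R(m)>0)\Biggr)^{1-\frac1k}\Biggl(\sum_{m\le2M}\E R(m)^k\Biggr)^{\frac1k}\\
&\ll\kappa\,\#\cE\cdot L^{-0.01(1-\frac1k)+\frac4k}\log L.
\end{align*}
The exponent of $L$ is negative, so this is impossible for large $x$. Hence $\#\cE<ML^{-4}$.

Now draw $\lceil L^{0.02}\rceil$ independent arrays, and call $m$ \emph{good} if $R(m)>0$ for at least one of them. An admissible $m\notin\cE$ fails to be good with probability at most $\exp(-L^{0.01})$. The expected number of admissible $m$ that are not good is therefore at most $2ML^{-4}$. Fix a choice of arrays for which the actual number obeys this bound.

Let $D$ be the product of all entries of these arrays that are at most $3G$, let $\rad D$ be the product of the primes dividing $D$, and put
\[
Q=D\,\varphi(\rad D).
\]
Then $\log Q\le2\log D\ll L^{0.02}\cdot s\cdot\log(3G)\ll L^{0.29}$. If $m$ is good and admissible, there is a divisor $g$ of $D$ such that $p_0=mg+1$ is prime. Since $p_0>M$, it does not lie in $\cP$, so $p_0\nmid D$. Every prime factor of $D/g$ divides $\rad D$, and hence
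\[
\varphi\Bigl(p_0\cdot\frac Dg\cdot\rad D\Bigr)=mg\cdot\frac Dg\cdot\varphi(\rad D)=Qm.
\]
The prime factors of this preimage are $p_0$ and elements of $\cP$.
\end{proof}

We can now count the pairs. Write $t=\varphi(n_0)$, let $X$ be large in terms of $n_0$, and put
\[
X'=X/t\quad\text{and}\quad x=X'\exp\bigl(-(\log X')^{0.3}\bigr).
\]

Suppose first that the hypothesis of Lemma~\ref{lem:ap} holds, and take $Q$ from Proposition~\ref{prop:multiplier}. There are $\gg ML^{-3}$ admissible $m$ for which $p=Qm-1$ is prime, and at most $2ML^{-4}$ of them are exceptions in the proposition. For each of the others, $p+1=\varphi(n)$ with $(n,n_0)=1$, and $p\nmid n_0$. Thus
\[
t(p-1)=\varphi(n_0p)\quad\text{and}\quad t(p-1)+2t=\varphi(n_0n).
\]
Moreover $p\le2Qx\le x\exp(L^{0.3})\le X'$. Distinct $m$ give distinct $p$, so
\[
T_{2t}(X)\gg ML^{-3}\ge x\exp(-L^{0.12})L^{-3}.
\]
For large $X$ this exceeds $X\exp(-(\log X)^{0.31})$, which is more than we need.

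Suppose instead that a primitive quadratic character of conductor $q_1\le\exp(L^{0.3})$ has an $L$-function with a real zero $\beta\ge1-L^{-3}$. Write $\beta=1-1/(\eta\log q_1)$, so that $\eta\ge L^{2.7}$. Heath-Brown \cite{HB} showed that such zeros produce twin primes. We use the form due to Tao and Ter\"av\"ainen \cite[Theorem~1.6]{TT}, which implies that, as $\eta\to\infty$,
\[
\sum_{n\le y}\Lambda(n)\Lambda(n+2)=\bigl(\mathfrak S(2)+o(1)\bigr)y
\quad\text{uniformly for }q_1^{100}\le y\le q_1^{\sqrt\eta}.
\]
We have $q_1^{100}\le\exp(100L^{0.3})$ and $q_1^{\sqrt\eta}\ge\exp(L^{1.35})$, so $y=X'$ lies in this range. Hence there are $\gg X'/(\log X')^2$ primes $p\in(n_0,X']$ such that $p+2$ is also prime. For each of them,
\[
t(p-1)=\varphi(n_0p)\quad\text{and}\quad t(p-1)+2t=\varphi\bigl(n_0(p+2)\bigr).
\]
So $T_{2t}(X)\gg_tX/(\log X)^2$ in this case, and Theorem~\ref{thm:main} holds in both. \qed

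\begin{thebibliography}{AGP94}

\bibitem[AGP94]{AGP}
W.~R. Alford, A.~Granville and C.~Pomerance, \emph{There are infinitely many Carmichael numbers}, Ann. of Math. (2) \textbf{139} (1994), 703--722.

\bibitem[FK20]{FK}
K.~Ford and S.~Konyagin, \emph{Gaps between totients}, arXiv:2007.05771 (2020).

\bibitem[FLP10]{FLP}
K.~Ford, F.~Luca and C.~Pomerance, \emph{Common values of the arithmetic functions $\phi$ and $\sigma$}, Bull. Lond. Math. Soc. \textbf{42} (2010), 478--488.

\bibitem[FR22]{FR}
\'E.~Fouvry and M.~Radziwi\l\l, \emph{Level of distribution of unbalanced convolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022), 537--568; arXiv:1811.08672.

\bibitem[FW19]{FW}
\'E.~Fouvry and M.~Waldschmidt, \emph{Sur la repr\'esentation des entiers par les formes cyclotomiques de grand degr\'e}, arXiv:1909.01892 (2019).

\bibitem[HB83]{HB}
D.~R. Heath-Brown, \emph{Prime twins and Siegel zeros}, Proc. London Math. Soc. (3) \textbf{47} (1983), 193--224.

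\bibitem[HR74]{HR}
H.~Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, London, 1974.

\bibitem[IK04]{IK}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[MV07]{MV}
H.~L. Montgomery and R.~C. Vaughan, \emph{Multiplicative number theory I. Classical theory}, Cambridge University Press, 2007.

\bibitem[Ope26]{OAI}
OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 24 September 2026, \url{https://github.com/openai/math}.

\bibitem[Pra55]{Prachar}
K.~Prachar, \emph{\"Uber die Anzahl der Teiler einer nat\"urlichen Zahl, welche die Form $p-1$ haben}, Monatsh. Math. \textbf{59} (1955), 91--97.

\bibitem[Ten15]{Ten}
G.~Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, 3rd ed., Grad. Stud. Math. 163, Amer. Math. Soc., 2015.

\bibitem[TT22]{TT}
T.~Tao and J.~Ter\"av\"ainen, \emph{The Hardy--Littlewood--Chowla conjecture in the presence of a Siegel zero}, J. Lond. Math. Soc. (2) \textbf{106} (2022), 3317--3378.

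\end{thebibliography}
\end{document}
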